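\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\newtheorem{claim}{Claim}
\newtheorem*{thmA}{Theorem 6.6}
\newtheorem*{thmB}{Theorem 6.5}
\newtheorem*{thmC}{Theorem 5.2}
\newtheorem*{thmD}{Theorem 4.5}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[On unrecognizable surface subgroups]{On Unrecognizable Surface Subgroups, and the Membership Problem in Hyperbolic and One-Relator Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

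\begin{abstract}
We construct a right-angled Artin group, and a word-hyperbolic group, for which no algorithm decides whether a homomorphism from a closed surface group is injective. Each contains a closed surface subgroup with unsolvable membership problem. In particular, the distortion of a finitely presented subgroup of a hyperbolic group need not have a recursive bound. The construction also shows that the subgroup membership problem is unsolvable in a hyperbolic free-by-cyclic group, and in the one-relator group $\gen{a,t\mid [[[a,t],t],t]=1}$.
\end{abstract}

\maketitle

\section{Introduction}

Graphs are finite and simplicial, except for those underlying graphs of groups. We write $[x,y]=x^{-1}y^{-1}xy$. A graph $\Gamma$ defines the {\em right-angled Artin group}
\[
A(\Gamma)=\gen{V(\Gamma)\mid [u,v]=1\text{ whenever $u$ and $v$ are adjacent}}.
\]
By a {\em closed surface group} we mean the fundamental group of a closed oriented surface of genus at least two. A {\em hyperbolic group} is a word-hyperbolic group.

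Which right-angled Artin groups contain closed surface groups has been studied in \cite{SDS,CW,Kim08,CSS,Kim10}. The main tool is a description of homomorphisms by curves. A {\em label-reading pair} $(\HH,\lambda)$ on a closed surface $S$, with underlying graph $\Gamma$, consists of a finite set $\HH$ of transversely oriented simple closed curves in general position and a labeling $\lambda\colon\HH\to V(\Gamma)$, such that curves which meet have equal or adjacent labels. Recording the signed labels crossed by a loop defines the {\em label-reading map} $\pi_1(S)\to A(\Gamma)$. Up to conjugation, every homomorphism arises in this way \cite{CW}.

To find a surface subgroup, one draws a pair and proves that its map is injective. To exclude surface subgroups, as Kim does for chordal and chordal bipartite graphs \cite{Kim10}, one extracts a kernel element from an arbitrary pair. Both tasks are instances of the following question. Crisp, Sageev and Sapir give partial algorithms for it and leave the general case open \cite[Section 2.3]{CSS}.

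\begin{que}
Is there an algorithm which decides whether a given label-reading pair induces an injective map?
\end{que}

We show that there is none, even for a fixed underlying graph.

\begin{thmA}
There is a graph $\Gamma$ such that no algorithm decides whether a label-reading pair on a closed surface, with underlying graph $\Gamma$, induces an injective map. There is also a torsion-free hyperbolic group $M$ such that no algorithm decides whether a homomorphism from a closed surface group to $M$ is injective.
\end{thmA}

The reason is that surface subgroups can be distorted beyond every computable bound. Let $H$ be a subgroup of a finitely generated group $G$. The {\em membership problem} for $H$ is to decide whether a word in the generators of $G$ represents an element of $H$. If $G$ has solvable word problem, and $H$ is finitely generated with recursively bounded distortion, then this problem is solvable.

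\begin{thmB}
Each of $M$ and $A(\Gamma)$ contains a closed surface subgroup with unsolvable membership problem.
\end{thmB}

Rips found finitely generated subgroups of hyperbolic groups with unsolvable membership problem \cite{Rips}, but they are not finitely presented. Among finitely presented subgroups of hyperbolic groups, Mitra obtained iterated exponential distortion \cite{Mitra}, and Brady, Dison and Riley obtained distortion exceeding any given primitive recursive function \cite{BDR}. To our knowledge, it was not known whether such a subgroup can have unsolvable membership problem. Our surface subgroup is built around a free subgroup of the following kind.

\begin{thmC}
There is a hyperbolic group $F_8\rtimes\Z$ containing a finitely generated free subgroup with unsolvable membership problem.
\end{thmC}

The simplest case of the construction takes place in a one-relator group. Whether the subgroup membership problem is solvable in all one-relator groups is a long-standing question; see the survey \cite{LN}. Gray showed that the corresponding problem for submonoids can be unsolvable \cite{Gray}.

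\begin{thmD}
The one-relator group $\gen{a,t\mid [[[a,t],t],t]=1}$ contains a finitely generated free subgroup with unsolvable membership problem.
\end{thmD}

This is the third hydra group of Dison and Riley \cite{DR}.

The proofs begin with a permutation of $\Z$ which is affine on residue classes and has a non-recursive orbit (Section 3). We realize it by the stable letter of an HNN extension over $\Z$, in an action whose point stabilizers are finitely generated and free. This gives a non-recursive double coset, which one more cyclic amalgamation converts into a subgroup (Section 4). Since all the edge groups are cyclic, the construction can be carried out among hyperbolic groups (Section 5). Finally, we regard free subgroups as fundamental groups of planar surfaces and cap off their boundaries (Section 6).

\medskip
{\bf Note.} The closest earlier result is a recent theorem of Kazachkov \cite{Kaz}: the right-angled Artin group on a cycle of length at least five contains a finitely generated free subgroup with unsolvable membership problem. Bridson had given finitely presented examples in other right-angled Artin groups \cite{Bridson}. These ambient groups are neither hyperbolic nor coherent, and we do not use either result. The statement about matrices in Corollary~\ref{cor:free} can also be deduced from Kazachkov's theorem, by the argument of Lemma~\ref{lem:cosets}. Our graph $\Gamma$ comes from virtual specialness and is not explicit.

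\section{Label-Reading Maps and Cyclic Splittings}

This section collects the facts that we quote. The first lets us pass from homomorphisms to curves.

\begin{prop}[{\cite{CW}, \cite[Proposition 2.1]{Kim10}}]\label{prop:lr}
Let $S$ be a closed surface. Up to conjugation, every homomorphism $\phi\colon\pi_1(S)\to A(\Gamma)$ is the label-reading map of a label-reading pair on $S$.
\end{prop}

The pair is obtained by gluing the sides of a dual van Kampen diagram for the image of the surface relator. Such a diagram can be found by a search, so the pair is computable from the images of the standard generators.

We will recognize free subgroups by the following consequence of Bass--Serre theory.

\begin{lem}\label{lem:stab}
Let $Q$ be an amalgamated product or an HNN extension with edge group $C$, and let $Q$ act on the right on a set $X$. Suppose that $C$ acts freely with finitely many orbits, and that the stabilizer of every point in every vertex group is finitely generated and free. Then the stabilizer in $Q$ of every point is finitely generated and free.
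\end{lem}

\begin{proof}
Let $K$ be the stabilizer of $x$, and let $K$ act on the Bass--Serre tree of $Q$. Its orbits of edges correspond to the double cosets $KqC$, hence to the $C$--orbits in $xQ$. There are finitely many of these. If $V$ is an edge group or a vertex group, then the stabilizer of $qV$ in $K$ is conjugate to the stabilizer of $xq$ in $V$. So $K$ is the fundamental group of a finite graph of finitely generated free groups with trivial edge groups.
\end{proof}

Let $\SSS$ denote the class of torsion-free hyperbolic groups which are virtually compact special. Roots of non-trivial elements are unique in a torsion-free hyperbolic group. Beyond this, we need only the following.

\begin{thm}\label{thm:S}
\leavevmode
\begin{enumerate}
\item There is an automorphism $\theta$ of the free group $F_3$ such that $F_3\rtimes_{\theta^n}\Z\in\SSS$ for all $n\ge1$.
\item Let $Q,Q'\in\SSS$. Then $Q*Q'\in\SSS$. If $x\in Q$ and $y\in Q'$ are non-trivial and $y$ is not a proper power, then $Q*_{x=y}Q'\in\SSS$.
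\item Let $x,y$ be non-trivial elements of $Q\in\SSS$. Suppose that $x$ is not a proper power, and that no non-trivial power of $x$ is conjugate to a power of $y$. Then $\gen{Q,u\mid uxu^{-1}=y}\in\SSS$.
\item Every group in $\SSS$ has a finite-index subgroup which embeds in a right-angled Artin group. In particular, it embeds in $\mathrm{GL}_d(\Z)$ for some $d$.
\end{enumerate}
\end{thm}

In (1), any atoroidal $\theta$ will do. Hyperbolicity is due to Bestvina--Feighn and Brinkmann \cite{BF,Brinkmann}, and virtual specialness to Hagen--Wise and Agol \cite{HaW,Agol}. In (2) and (3), hyperbolicity is the combination theorem for cyclic edge groups \cite{BF,KM}. Cyclic subgroups of hyperbolic groups are quasiconvex, so virtual specialness follows from Wise's hierarchy theorem \cite[Theorem 13.3]{Wise}. Part (4) is due to Haglund and Wise \cite{HW}.

\section{A Permutation with a Non-Recursive Orbit}

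\begin{defn}
A map $f\colon\Z\to\Z$ is a {\em Conway map} with {\em modulus} $N$ if there are positive integers $m_0,\ldots,m_{N-1}$ such that
\[
f(r+Nq)=f(r)+m_rq\qquad(0\le r<N,\ q\in\Z).
\]
\end{defn}

The composition of Conway maps with moduli $N$ and $N'$ is a Conway map with modulus $NN'$. The next lemma is Conway's encoding of register machines \cite{Conway}, with one extra prime which counts the steps.

\begin{lem}\label{lem:conway}
There is a Conway map $f$ such that $f(n)>n$ for $n>0$, $f(n)\le0$ for $n\le0$, and the set
\[
\OO=\{n\in\Z\mid f^i(n)=f^j(1)\text{ for some }i,j\ge0\}
\]
is not recursive.
\end{lem}

\begin{proof}
A register machine has registers $1,\ldots,d$ holding non-negative integers, and instructions $I_1,\ldots,I_l$. Each $I_i$ has one of two forms:
\begin{enumerate}
\item[(a)] add one to register $j$ and go to $I_{i'}$;
\item[(b)] if register $j$ is non-zero, subtract one from it and go to $I_{i'}$; otherwise go to $I_{i''}$.
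\end{enumerate}
Going to $I_0$ means halting. There is such a machine for which it is undecidable, given $k$, whether the computation starting at $I_1$ with registers $(k,0,\ldots,0)$ halts \cite{Minsky}. By adding instructions, we may assume that it empties all the registers before halting.

Choose distinct primes $a_1,\ldots,a_d,c_1,\ldots,c_l$, with product $N$, and a prime $z>N$. Put $c_0=1$. The configuration at $I_i$ with registers $(k_1,\ldots,k_d)$ is coded by $c_ia_1^{k_1}\cdots a_d^{k_d}$. If $n$ is divisible by exactly one of $c_1,\ldots,c_l$, say $c_i$, put
\[
\mu(n)=
\begin{cases}
c_{i'}a_j/c_i&\text{if $I_i$ has form (a)},\\
c_{i'}/(c_ia_j)&\text{if $I_i$ has form (b) and $a_j\mid n$},\\
c_{i''}/c_i&\text{if $I_i$ has form (b) and $a_j\nmid n$}.
\end{cases}
\]
For all other $n$, put $\mu(n)=1$. Then $\mu(n)$ depends only on $n$ modulo $N$, the number $\mu(n)n$ is an integer, and $N\mu(n)$ is a positive integer. So $f(n)=z\mu(n)n$ is a Conway map. It satisfies the two inequalities because $z\mu(n)>1$.

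We have $f^j(1)=z^j$. Also, $f^i(c_1a_1^k)$ is $z^i$ times the code of the configuration reached from the input $k$ after $i$ steps, where a halted machine stays as it is. This is a power of $z$ exactly when the machine has halted. Hence $c_1a_1^k\in\OO$ if and only if the machine halts on the input $k$.
\end{proof}

The map $f$ is not injective. To obtain a permutation, we walk around the tree with vertex set $\OO$ and edges $\{n,f(n)\}$. This device for making a computation reversible is due to Lange, McKenzie and Tapp \cite{LMT}. The inequality $f(n)>n$ makes the tree one-ended, so that a single walk covers all of it.

\begin{lem}\label{lem:perm}
There is a bijective Conway map $\sigma$ such that the orbit $\{\sigma^j(2)\mid j\in\Z\}$ is a non-recursive subset of $\{2,3,4,\ldots\}$.
\end{lem}

\begin{proof}
Let $f$ be as in Lemma~\ref{lem:conway}, with modulus $N$ and coefficients $m_r$. Let $\iota$ be the Conway map which interchanges $2n$ and $2n+1$ for each $n$.

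Since $f$ is injective on each residue class modulo $N$, we can list the preimages of an integer $v$ as $n_1,\ldots,n_k$ in increasing order of their residues. Here $k=0$ is allowed. As $v$ varies, the cycles
\[
(2v,\ 2n_1+1,\ \ldots,\ 2n_k+1)
\]
partition $\Z$. Let $\rho$ be the permutation with these cycles, and put $\sigma=\rho\circ\iota$.

\begin{claim}
$\sigma$ is a Conway map.
\end{claim}

Let $\ell$ be a common multiple of the $m_r$. Sending a preimage $n$ with residue $r$ to $n+(N\ell/m_r)q$ is a residue-preserving bijection from $f^{-1}(v)$ to $f^{-1}(v+\ell q)$. So, when $v$ is replaced by $v+\ell q$, each entry of the above cycle changes by $q$ times a positive integer independent of $q$. Adding $2N\ell q$ to $2v$ adds $\ell Nq$ to $v$. Adding $2N\ell q$ to $2n+1$, where $n$ has residue $r$, adds $\ell m_rq$ to $v=f(n)$. It follows that $\rho$ is a Conway map with modulus $2N\ell$. This proves the claim.

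\begin{claim}
Let $v>0$. The integers $2v$, $2v+1$, and $2n$ for $n\in f^{-1}(v)$, lie in one $\sigma$--orbit.
\end{claim}

We use induction on $v$. If $v$ has no preimages, then $\sigma(2v+1)=2v$. Otherwise
\[
\sigma(2v+1)=2n_1+1,\qquad\sigma(2n_i)=2n_{i+1}+1\ \ (i<k),\qquad\sigma(2n_k)=2v.
\]
Since $0<n_i<v$, the integers $2n_i+1$ and $2n_i$ lie in one orbit by induction. The claim follows.

The set $\OO$ consists of positive integers and is closed under taking images and preimages by $f$. So $\{2n,2n+1\mid n\in\OO\}$ is a union of cycles of $\iota$, and also of $\rho$. By Claim 2, it is a single $\sigma$--orbit. It contains $2$, and it is not recursive because $\OO$ is not.
\end{proof}

\section{From Orbits to Subgroups}

The construction of this section will be applied twice, so we isolate what it needs.

\begin{defn}\label{defn:adm}
Let $T$ be a finitely generated group, let $\pi\colon T\to\Z^2$ be a homomorphism, and let $t,s\in T$ satisfy $\pi(t)=(1,0)$ and $\pi(s)=(0,1)$. We call $(T,\pi,t,s)$ {\em admissible} if $\pi^{-1}(\gen{(i,j)})$ is finitely generated and free whenever $i\ne0$ and $j\ne0$. In this case we put
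\[
E=\gen{T,g\mid gtg^{-1}=s}.
\]
\end{defn}

For example, $T=\Z^2$ with the identity map is admissible.

\begin{lem}\label{lem:K}
Let $(T,\pi,t,s)$ be admissible. Then $E$ has a finitely generated free subgroup $K$ such that $K\cap\gen{t}=K\cap\gen{g}=\{1\}$ and
\[
D=\{n\in\Z\mid t^n\in K\gen{g}\}
\]
is a non-recursive set of non-negative integers.
\end{lem}

\begin{proof}
Let $\sigma$ be as in Lemma~\ref{lem:perm}. We now write $N$ for the modulus of $\sigma$, $m_r$ for its coefficients, and $\ell$ for a positive common multiple of the $m_r$. Define three permutations of $X=\Z\times\{0,1,2\}$, acting on the right, by the following table. In the middle row, $r$ is the residue of $n$ modulo $N$.
\[
\begin{array}{c|ccc}
x&xt&xs&xg\\ \hline
(n,0)&(n+1,0)&(n+N,0)&(n,1)\\
(n,1)&(n+N,1)&(n+N\ell/m_r,1)&(\sigma(n),2)\\
(n,2)&(n+\ell,2)&(n+1,2)&(n,0)
\end{array}
\]
The permutations $t$ and $s$ act as positive translations on each of the sets $\Z\times\{0\}$, $(r+N\Z)\times\{1\}$ and $\Z\times\{2\}$. So they commute, and $T$ acts on $X$ through $\pi$. We also have $xsg=xgt$ for all $x$. This is immediate in the first and last rows, and in the middle row it is the identity $\sigma(n+N\ell/m_r)=\sigma(n)+\ell$. Hence $E$ acts on $X$.

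Let $K$ be the stabilizer of $x_0=(2,0)$. The edge group $\gen{t}$ acts freely on $X$, with $1+N+\ell$ orbits. The stabilizer of a point in $\Z^2$ has the form $\{(i,j)\mid pi+qj=0\}$ for some positive integers $p,q$, so it is generated by a vector with non-zero coordinates. By admissibility and Lemma~\ref{lem:stab}, $K$ is finitely generated and free. Clearly $K\cap\gen{t}=\{1\}$.

The $\gen{g}$--orbit of $x_0$ meets $\Z\times\{0\}$ in the points $x_0g^{3j}=(\sigma^j(2),0)$. A non-recursive set is infinite, so $K\cap\gen{g}=\{1\}$. Finally, $t^n\in K\gen{g}$ if and only if $x_0t^n\in x_0\gen{g}$, that is, if and only if $n+2$ lies in the $\sigma$--orbit of $2$.
\end{proof}

\begin{rem}
For $T=\Z^2$, the group $E$ is the $3$--manifold group which Burns, Karrass and Solitar showed is not subgroup separable \cite{BKS}. The subgroup $K$ is analogous to the horizontal surface subgroups of Rubinstein and Wang \cite{RW}. The membership problem for $K$ itself is then solvable \cite{FW}, so the next step is needed.
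\end{rem}

\begin{prop}\label{prop:H}
Let $E$, $K$ and $D$ be as in Lemma~\ref{lem:K}. Let $\Lambda=B\rtimes\gen{g}$, where $B$ is a non-trivial finitely generated free group, and fix $\beta\in B\setminus\{1\}$. Put
\[
G=E*_{\gen{g}}\Lambda,\qquad H=\gen{K,B}\le G.
\]
\begin{enumerate}
\item $H=K*B$ is finitely generated and free, and $H\cap\gen{t}=\{1\}$.
\item If $n\in D$, then $t^n\beta t^{-n}\in H$.
\item If $n\notin D$, then $t^n\beta t^i\notin H$ for all $i$, and $t^n\beta t^i\beta^{-1}t^{-n}\notin H$ for all $i\ne0$.
\end{enumerate}
In particular, the membership problem for $H$ in $G$ is unsolvable.
\end{prop}

\begin{proof}
Let $o$ be the vertex fixed by $E$ in the Bass--Serre tree of $G$. Consider a product
\begin{equation}\label{eq:nf}
h=x_0b_1x_1\cdots b_lx_l,\qquad x_i\in E,\quad b_i\in\Lambda\setminus\gen{g},\quad x_1,\ldots,x_{l-1}\notin\gen{g}.
\end{equation}
The geodesic from $o$ to $ho$ has length $2l$. If $l\ge1$, its first edge is $x_0\gen{g}$.

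Both $K$ and $B$ meet $\gen{g}$ trivially. So the normal form of an element of $K*B$ is a product of the form \eqref{eq:nf}, with every $x_i$ in $K$. It follows that $K*B\to G$ is injective and that $H\cap E=K$. This proves (1).

If $n\in D$, write $t^n=kg^j$ with $k\in K$. Since $g$ normalizes $B$,
\[
t^n\beta t^{-n}=k\,(g^j\beta g^{-j})\,k^{-1}\in H.
\]
This proves (2).

We have $t^i\notin\gen{g}$ for $i\ne0$. So each element in (3) has the form \eqref{eq:nf}, with $l\ge1$ and $x_0=t^n$. If it belongs to $H$, then comparing first edges gives $t^n\gen{g}=k\gen{g}$ for some $k\in K$. This means $n\in D$.
\end{proof}

\begin{thm}\label{thm:onerel}
The one-relator group $\gen{a,t\mid [[[a,t],t],t]=1}$ contains a finitely generated free subgroup with unsolvable membership problem.
\end{thm}

\begin{proof}
Call this group $Y$, and put $g=a^{-1}ta$ and $s=gtg^{-1}$. In the free group on $a$ and $t$ we have
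\[
[a,t]=g^{-1}t,\qquad[[a,t],t]=t^{-1}s^{-1}t^2.
\]
So the defining relation is equivalent to $[s,t]=1$, and
\[
Y=\gen{t,s,g,a\mid [s,t]=1,\ gtg^{-1}=s,\ a^{-1}ta=g}.
\]
Thus $Y$ is an HNN extension, with stable letter $a$, of the group $E$ associated with $T=\gen{t,s}\cong\Z^2$. By Britton's lemma, $E$ and $a^{-1}Ea$ generate their amalgamated product over $\gen{g}$. The second factor contains
\[
\Lambda=a^{-1}Ta=\gen{a^{-1}sa}\times\gen{g}.
\]
So $E*_{\gen{g}}\Lambda$ embeds in $Y$, and Proposition~\ref{prop:H} applies with $B=\gen{a^{-1}sa}$.
\end{proof}

\section{Making the Ambient Group Hyperbolic}

We now remove the free abelian subgroups by replacing an infinite cyclic group with a hyperbolic group that maps onto it. A similar idea underlies the hyperbolic hydra groups of \cite{BDR}.

Let $B=F_3$. Choose a positive power of the automorphism in Theorem~\ref{thm:S}~(1) which acts trivially on $H_1(B;\Z/2\Z)$, and let $\Lambda_0=B\rtimes\gen{t}\in\SSS$ be its mapping torus. Let $\chi\colon\Lambda_0\to\Z$ be the homomorphism with kernel $B$ and $\chi(t)=1$.

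\begin{lem}\label{lem:T}
There is an admissible $(T,\pi,t,s)$ such that $T\in\SSS$.
\end{lem}

\begin{proof}
Let $b$ be a basis element of $B$, and put
\[
T=\gen{\Lambda_0,s\mid sts^{-1}=tb}.
\]
The element $t$ is not a proper power in $\Lambda_0$, since $\chi(t)=1$. Suppose that $t^i$ is conjugate to $(tb)^j$ in $\Lambda_0$, with $i\ne0$. Applying $\chi$ gives $i=j$, and uniqueness of roots then shows that $t$ is conjugate to $tb$. This is impossible, as $b$ is non-trivial in $H_1(\Lambda_0;\Z/2\Z)$. So $T\in\SSS$ by Theorem~\ref{thm:S}~(3).

Define $\pi$ by $\pi(x)=(\chi(x),0)$ for $x\in\Lambda_0$ and $\pi(s)=(0,1)$. Let $C=\gen{(i,j)}$ with $j\ne0$, and let $T$ act on $\Z^2/C$ by translations through $\pi$. The edge group $\gen{t}$ acts freely with $|j|$ orbits, and the stabilizer of each point in $\Lambda_0$ is $B$. By Lemma~\ref{lem:stab}, $\pi^{-1}(C)$ is finitely generated and free.
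\end{proof}

\begin{thm}\label{thm:fbc}
There is a hyperbolic group $F_8\rtimes\Z$ containing a finitely generated free subgroup with unsolvable membership problem.
\end{thm}

\begin{proof}
Take $T$ from Lemma~\ref{lem:T}. Since $\pi(t)$ and $\pi(s)$ form a basis of $\Z^2$, the element $t$ is not a proper power in $T$, and none of its non-trivial powers is conjugate to a power of $s$. So $E\in\SSS$.

Let $\Lambda=B\rtimes\gen{g}$ be a second copy of $\Lambda_0$, with $g$ in the place of $t$. As $g$ is not a proper power in $\Lambda$, the group $G=E*_{\gen{g}}\Lambda$ is in $\SSS$. Proposition~\ref{prop:H} provides the required subgroup $H\le G$.

It remains to see that $G$ is free-by-cyclic. Define $G\to\Z$ by killing both copies of $B$ and sending $t,s,g$ to $1$. In each of the three splittings used to build $T$, $E$ and $G$, the edge group maps isomorphically onto $\Z$. So at each stage the kernel acts on the Bass--Serre tree with trivial edge stabilizers and with the same quotient graph as the whole group. The kernels in $T$, $E$ and $G$ are therefore $B*\Z$, $B*\Z*\Z$ and $B*\Z*\Z*B\cong F_8$.
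\end{proof}

\section{Closing Up Surfaces}

In this section, $G\in\SSS$ and $H$ are the groups from the proof of Theorem~\ref{thm:fbc}, and $t,\beta,D$ are as in Proposition~\ref{prop:H}. Fix a free basis $h_1,\ldots,h_k$ of $H$, and put $L=G*\gen{w}\in\SSS$, where $w$ has infinite order.

\begin{lem}\label{lem:cosets}
Let $p_0,\ldots,p_m\in G$ and $w_j=p_jwp_j^{-1}$. The list $h_1,\ldots,h_k,w_0,\ldots,w_m$ freely generates a free subgroup of $L$ if and only if the cosets $Hp_0,\ldots,Hp_m$ are distinct.
\end{lem}

\begin{proof}
The kernel of the retraction $L\to G$ is free on the elements $xwx^{-1}$, $x\in G$. Likewise, if $F$ is free on letters $W_0,\ldots,W_m$, then the kernel of $H*F\to H$ is free on the elements $hW_jh^{-1}$, $h\in H$. The map $H*F\to L$ sending $W_j$ to $w_j$ is injective exactly when its restriction to this kernel is. That restriction sends $hW_jh^{-1}$ to the basis element $(hp_j)w(hp_j)^{-1}$. So it is injective exactly when $(h,j)\mapsto hp_j$ is.
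\end{proof}

\begin{cor}\label{cor:free}
No algorithm decides whether $k+2$ given elements of the hyperbolic group $L$ freely generate a free group. The same holds for $k+2$ matrices in $\mathrm{GL}_d(\Z)$, for some fixed $d$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:cosets} with $p_0=1$ and $p_1=t^n\beta t^{-n}$. The two cosets are distinct if and only if $n\notin D$. The second statement follows from Theorem~\ref{thm:S}~(4).
\end{proof}

To pass to closed surfaces, we attach one-holed tori to $L$. The target has to be fixed, so only finitely many tori may be used. We therefore move from $1$ to $t^n\beta t^{-n}$ in bounded steps.

\begin{defn}\label{defn:M}
Let $\CCC\subseteq L\setminus\{1\}$ consist of
\[
h_1,\ \ldots,\ h_k,\qquad(h_1\cdots h_k)^{-1}w,\qquad w^{-1}uwu^{-1}\ \ (u=t,\beta,t^{-1}),\qquad w^{-1}.
\]
Define
\[
M=\gen{L,\ x_c,y_c\ (c\in\CCC)\mid[x_c,y_c]=c\ \ (c\in\CCC)}.
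\]
A {\em walk} is a sequence $p=(p_0,\ldots,p_m)$ in $G$ such that $p_0=1$ and $p_{j-1}^{-1}p_j\in\{t,\beta,t^{-1}\}$ for each $j\ge1$. Given a walk, put $w_j=p_jwp_j^{-1}$ and $\gamma=k+m+2$, and let $z_1,\ldots,z_\gamma$ be the list
\[
h_1,\ \ldots,\ h_k,\quad(h_1\cdots h_k)^{-1}w_0,\quad w_0^{-1}w_1,\ \ldots,\ w_{m-1}^{-1}w_m,\quad w_m^{-1}.
\]
Then $z_1\cdots z_\gamma=1$, and $z_i=q_ic_iq_i^{-1}$ for an evident $c_i\in\CCC$ and $q_i\in\{p_0,\ldots,p_m\}$. Let $S_p$ be the closed surface of genus $\gamma$, with
\[
\pi_1(S_p)=\gen{X_1,Y_1,\ldots,X_\gamma,Y_\gamma\mid[X_1,Y_1]\cdots[X_\gamma,Y_\gamma]=1}.
\]
Define $\phi_p\colon\pi_1(S_p)\to M$ by $\phi_p(X_i)=q_ix_{c_i}q_i^{-1}$ and $\phi_p(Y_i)=q_iy_{c_i}q_i^{-1}$.
\end{defn}

The element $[x_c,y_c]$ is not a proper power in the free group $\gen{x_c,y_c}$. So $M\in\SSS$, by repeated use of Theorem~\ref{thm:S}~(2). We fix a finite-index subgroup $M'\le M$, a graph $\Gamma$, and an embedding $M'\le A(\Gamma)$.

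\begin{lem}\label{lem:cap}
The map $\phi_p$ is injective if and only if the cosets $Hp_0,\ldots,Hp_m$ are distinct. In that case, its image meets $G$ exactly in $H$.
\end{lem}

\begin{proof}
Write $\phi=\phi_p$ and $Z_i=[X_i,Y_i]$. The subgroup $P=\gen{Z_1,\ldots,Z_\gamma}$ is the fundamental group of a sphere with $\gamma\ge3$ holes. It has a free basis consisting of $Z_1,\ldots,Z_k$ and the products $Z_1\cdots Z_{k+1+j}$ for $0\le j\le m$. This basis is sent to $h_1,\ldots,h_k,w_0,\ldots,w_m$. By Lemma~\ref{lem:cosets}, $\phi|_P$ is injective if and only if the cosets are distinct. Assume from now on that they are.

The group $\pi_1(S_p)$ splits as a star of groups with central group $P$, leaf groups $\gen{X_i,Y_i}$ and edge groups $\gen{Z_i}$. Similarly, $M$ splits as a star with central group $L$, leaf groups $\gen{x_c,y_c}$ and edge groups $\gen{c}$. There is a $\phi$--equivariant map $\Phi$ between the Bass--Serre trees which sends the vertex $P$ to the vertex $L$, and the edge $\gen{Z_i}$ to the edge $q_i\gen{c_i}$ of type $c_i$.

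We check that $\Phi$ is locally injective. At the vertex $\gen{X_i,Y_i}$, this holds because $\phi$ maps that group isomorphically onto $q_i\gen{x_{c_i},y_{c_i}}q_i^{-1}$, and maps the edge group onto the edge group. At the vertex $P$, suppose that two edges $u\gen{Z_i}$ and $u'\gen{Z_j}$, with $u,u'\in P$, have the same image. Then $c_i=c_j$ and $\phi(u)q_i\gen{c_i}=\phi(u')q_j\gen{c_i}$. Hence $\phi(uZ_iu^{-1})=\phi(u'Z_ju'^{-1})$, and so $uZ_iu^{-1}=u'Z_ju'^{-1}$ in $P$. Since $\gamma\ge3$, the elements $Z_1,\ldots,Z_\gamma$ are distinct in $H_1(P)$, and each generates its own centralizer in $P$. So $i=j$ and $u\gen{Z_i}=u'\gen{Z_i}$.

A locally injective map of trees is injective. So any element whose image lies in $L$ fixes the vertex $P$; that is, $\phi^{-1}(L)=P$. In particular $\ker\phi\le P$, and $\phi$ is injective. Moreover, the image of $\phi$ meets $L$ in $\gen{H,w_0,\ldots,w_m}$. Applying the retraction $L\to G$ shows that this subgroup meets $G$ in $H$.
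\end{proof}

\begin{thm}\label{thm:member}
Each of $M$ and $A(\Gamma)$ contains a closed surface subgroup with unsolvable membership problem.
\end{thm}

\begin{proof}
Let $\Sigma$ be the image of $\phi_p$ for the trivial walk $p=(1)$. By Lemma~\ref{lem:cap}, $\Sigma$ is a closed surface group and $\Sigma\cap G=H$. So $t^n\beta t^{-n}\in\Sigma$ if and only if $n\in D$.

The subgroup $\Sigma'=\Sigma\cap M'$ is a closed surface subgroup of $A(\Gamma)$, and $\Sigma$ is a finite union of cosets $y_i\Sigma'$. Given $x\in M$, one can decide whether $y_i^{-1}x\in M'$ and, if so, write this element in the generators of $A(\Gamma)$. So a solution to the membership problem for $\Sigma'$ in $A(\Gamma)$ would give one for $\Sigma$ in $M$.
\end{proof}

\begin{thm}\label{thm:inj}
There is a graph $\Gamma$ such that no algorithm decides whether a label-reading pair on a closed surface, with underlying graph $\Gamma$, induces an injective map. There is also a torsion-free hyperbolic group $M$ such that no algorithm decides whether a homomorphism from a closed surface group to $M$ is injective.
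\end{thm}

\begin{proof}
We use the $M$ and $\Gamma$ fixed above. For $n\ge0$, consider the walk
\[
p=(1,\ t,\ \ldots,\ t^n,\ t^n\beta,\ t^n\beta t^{-1},\ \ldots,\ t^n\beta t^{-n}).
\]
If $n\in D$, then its first and last terms lie in the same right coset of $H$. Conversely, a coincidence between the cosets of two different terms puts in $H$ an element of one of the forms
\[
t^i\ \ (i\ne0),\qquad t^n\beta t^i,\qquad t^n\beta t^i\beta^{-1}t^{-n}\ \ (i\ne0).
\]
By Proposition~\ref{prop:H}, this cannot happen when $n\notin D$. So Lemma~\ref{lem:cap} shows that $\phi_p$ is injective if and only if $n\notin D$. As $\phi_p$ is computable from $n$, the statement about $M$ follows.

From the action of $\pi_1(S_p)$ on the finite set $M/M'$, one can construct the finite cover $S'$ of $S_p$ corresponding to $\phi_p^{-1}(M')$, together with the restriction $\phi'\colon\pi_1(S')\to M'\le A(\Gamma)$. Surface groups are torsion-free, so $\phi'$ is injective if and only if $\phi_p$ is. By Proposition~\ref{prop:lr}, we can compute a label-reading pair on $S'$ which induces $\phi'$ up to conjugation. This pair induces an injective map if and only if $n\notin D$.
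\end{proof}

\begin{rem}
For a hyperbolic target, the genus in Theorem~\ref{thm:inj} has to be unbounded. For a fixed $S$, the group $M$ has finitely many conjugacy classes of subgroups isomorphic to $\pi_1(S)$ \cite{Delzant}. Since surface groups are Hopfian, a homomorphism $\pi_1(S)\to M$ is injective exactly when its image belongs to one of these classes. This condition and the existence of a non-trivial kernel element can both be confirmed by a search. We do not know whether injectivity is decidable when both $S$ and a right-angled Artin target are fixed.
\end{rem}

\end{document}
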